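\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\To}{\mathbb T}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\tD}{\widetilde D}
\newcommand{\one}{\mathbf 1}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
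\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic failure of the Bethe--Sommerfeld property]
{Generic failure of the Bethe--Sommerfeld property for smooth 2D periodic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Laplace--Beltrami operator of a smooth doubly periodic metric in the plane. We describe a set of metrics, open in the $C^2$ topology and dense in the $C^1$ topology, in which a $C^\infty$-generic metric has infinitely many spectral gaps. The same holds within every conformal class, and in particular for the operators $-\rho^{-1}\Delta$. The set is defined by the presence of one elliptic closed geodesic which crosses all geodesics. As a consequence, a generic periodic metric of class $C^1$ has infinitely many gaps.
\end{abstract}

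\maketitle

\section{Introduction}

Let $\Ga\subset\R^2$ be a lattice, $\To:=\R^2/\Ga$, and let
\begin{equation}
H_g=-\De_g
\end{equation}
be the Laplace--Beltrami operator of a smooth $\Ga$-periodic Riemannian metric $g$ on $\R^2$. For $g=\rho\,|dx|^2$ this is $-\rho^{-1}\De$, the operator of a periodic membrane and of the TM modes of a planar photonic crystal. The spectrum $\sigma(H_g)$ is a locally finite union of bands, which may be separated by {\it gaps}. An operator has the {\it Bethe--Sommerfeld property} if the number of its gaps is finite.

Schr\"odinger operators with smooth periodic potentials have this property in all dimensions $d\ge2$; see \cite{DT} for $d=2$ and \cite{Pa} for the general case. So does the Laplacian with any smooth periodic perturbation of order less than two \cite{PSo}. This finiteness is an ingredient of the theorem of Parnovski and Shterenberg \cite{PSh}, who make the edges of gaps non-degenerate one gap after another, and who suggest extending their result to periodic second order coefficients. For potentials, generic non-degeneracy of the edges has now been established by Tao and Yang \cite{TY}. When the leading coefficients vary, even the number of gaps is poorly understood, see \cite[Section 6.1.3]{Ku}.

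Periodic metrics with one gap, with any finite number of gaps, and with approximately prescribed gaps were constructed in \cite{DH}, \cite{Gr,Po} and \cite{Kh} respectively. In \cite{Po} the number of gaps of a periodic manifold is expected to be always finite. Finiteness is known for $\rho=\rho_1(x_1)+\rho_2(x_2)$, see \cite{Vo}. Recently Ammari, Gao and Qiu \cite{AGQ} showed that $-\mathrm{div}\,A\nabla$ has infinitely many gaps for an $L^1$-generic bounded measurable $A$, and conjectured that this cannot happen if $A$ is continuous.

Our aim is to show that for smooth coefficients the failure of the Bethe--Sommerfeld property is typical in a large open set. Let $\CU$ be the set of smooth periodic metrics which have a primitive closed geodesic $\ga_0$ {\it in the plane} with the following properties.

A. It is elliptic: its linearised Poincar\'e map has non-real eigenvalues.

B. Its projection to $\To$ contains an arc which is free of multiple points and has a pair of conjugate points in its interior.

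C. It intersects itself, the union of its translates $\ga_0+\ga$, $\ga\in\Ga$, is connected, and every geodesic meets one of these translates transversally.

\begin{thm}\label{main}
{\rm(a)} The set $\CU$ is open in the $C^2$ topology. Its intersection with any conformal class is dense in that class in the $C^1$ topology.

{\rm(b)} The metrics $g\in\CU$ for which $\sigma(H_g)$ has infinitely many gaps form a dense $G_\de$ subset of $\CU$ in the $C^\infty$ topology. The same is true for the intersection of $\CU$ with any conformal class.
\end{thm}

\begin{cor}\label{C1}
In the space of $\Ga$-periodic metrics of class $C^1$, those with infinitely many gaps form a dense $G_\de$ set. The same is true in the space of positive periodic $C^1$ densities $\rho$.
\end{cor}

\begin{rem}
1. Part (b) says that in $\CU$ the smooth metrics with the Bethe--Sommerfeld property are the exceptional ones. By part (a), $\CU$ contains densities arbitrarily $C^1$-close to a constant.

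2. By Moser's theorem \cite{Mo}, a periodic change of variables makes the volume form of $g$ constant, and then $H_g=-\mathrm{div}\,g^{-1}\nabla$. Hence the planar conjecture of \cite{AGQ} is false, also for smooth $A$.

3. Genericity is understood in the sense of Baire. We claim nothing about almost all metrics, real-analytic metrics, or smooth metrics outside $\CU$. The proof uses $d=2$ in an essential way (Lemmas \ref{lens} and \ref{couple}), and we have no result for $d\ge3$.

4. Several ideas are borrowed. Resonators were used to create gaps in \cite{SA}, and products of eigenfunctions to control multiple eigenvalues in \cite{CdV}. Open sets of periodic points near elliptic orbits appear in \cite{GT}, and the Nash--Moser theorem was combined with the X-ray transform in \cite{Gu}. Subsection \ref{towers} uses Rokhlin towers in the spirit of \cite{Be}. Subsection \ref{patch} constructs a quantitative version of a spectral section \cite{MP}.
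\end{rem}

Section \ref{facts} contains the notation and the standard facts that we need. Part (b) of Theorem \ref{main} is proved in Section \ref{approach}. In Section \ref{examples} we construct metrics in $\CU$ and prove part (a) and Corollary \ref{C1}.

\section{General facts}\label{facts}

Fix a cell $\Omega$ of $\Ga$ and denote by $\tau_\ga$ the translation by $\ga\in\Ga$. A periodic operator $A$ has Floquet fibres $A(k)$ acting in $L^2(\Omega)$. We use the representation in which $A(k)$ is periodic in the quasimomentum $k$. If $A$ is real, then $A(-k)=\overline{A(k)}$. The Lipschitz constant of $A(k)$ is at most $C(\|A\|+\|[x,A]\|)$.

By the min-max principle, a $C^0$-small change of $g$ multiplies all eigenvalues of $H_g(k)$ by factors uniformly close to one. Therefore the sets
\begin{equation}\label{On}
\CO_n:=\{g:\ [n,\infty)\not\subset\sigma(H_g)\}
\end{equation}
are open in $C^0$. Their intersection is the set of metrics with infinitely many gaps.

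We will work with a small parameter $h$ and metrics $g_h=e^{2hw_h}g_1$, where $g_1$ is fixed and $w_h$ is bounded in $C^\infty(\To)$. Put
\begin{equation}
D:=\frac{h^2H_{g_h}-1}{2h}.
\end{equation}
If $W$ is a small real periodic function, then
\begin{equation}\label{conf}
D+W\text{ is invertible}\iff h^{-2}\notin\sigma\bigl(H_{(1-2hW)g_h}\bigr).
\end{equation}
A {\it ray} is a trajectory of the geodesic flow of $g_1$ in the unit cosphere bundle $S^*\R^2$, and $\iota(x,\xi):=(x,-\xi)$. We write $|\De|$ for the symplectic area of a disc $\De$ transversal to the rays, and $\vol$ for the Liouville measure (area times time). Two compact sets $\CK,\CK'\subset S^*\R^2$ {\it cross inside} an open set $U\subset\R^2$ if for all $z\in\CK$ and $z'\in\CK'$ the geodesics issuing from $z$ and $z'$ (in either time direction) reach a transversal intersection without leaving $U$. If $U=\R^2$, we just say that they cross.

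A quantity is {\it tempered} if its norm is $O(h^{-C})$ for some $C$. It is {\it negligible} if its norm is $O(h^\infty)$, and $\equiv$ denotes equality up to negligible terms. Families $s=(s_1,\dots,s_m)$ of functions always have $m\le h^{-C}$, and estimates for them refer to the operator $\C^m\to L^2$. We denote by $\WF(s)$ the part of the semiclassical wave front set of this operator which lies in $S^*\R^2$. We use the calculus of \cite{Zw}, and in particular the following facts.

(F1) Let $s$ be tempered and compactly supported. If $\WF(s)=\emptyset$, then $s\equiv Dw$ with $w$ tempered and supported near $\supp s$. If $s$ is microlocalised near a point of $S^*\R^2$, then $s=e^{-itD}s+Dw$ with $w=i\int_0^te^{-it'D}s\,dt'$. Up to negligible terms, this $w$ is supported near the corresponding geodesic segment.

(F2) Near an embedded flow box with base $\De$, a microlocally unitary Fourier integral operator $F$ conjugates $D$ to $-i\partial_t$ on $L^2(\R_t\times\R)$. The microlocal solutions of $Du=0$ are $F(1\otimes v)$. For any $\ep>0$ and small $h$, there are $n$ orthonormal functions $v_a$ microlocalised in $\De$, with $|2\pi hn-|\De||<\ep$.

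(F3) Let $t_0<1$ be smaller than the length of every closed geodesic on $\To$. If $f$ is a Schwartz function whose Fourier transform is supported in $(-t_0,t_0)$, then, uniformly in $k$,
\begin{equation}\label{weyl}
\tr f(D(k))=\frac{\vol(S^*\To)}{2\pi h}\,\frac1{2\pi}\int f+o(h^{-1}).
\end{equation}

An {\it array} is an operator $S:\ell^2(\Ga;\C^m)\to L^2(\R^2)$ of the form $Sy=\sum_{\ga,j}y_{\ga,j}\tau_\ga s_j$. Its {\it columns} $s_j$ are real, tempered and supported in a ball independent of $h$. We put $\WF(S):=\WF(s_1,\dots,s_m)$. A periodic operator $B$ in $\ell^2(\Ga;\C^m)$ is a sum $\sum_\ga B_\ga\tau_\ga$, and its {\it range} is the set of $\ga$ with $B_\ga\ne0$. All such $B$ below are real, symmetric, tempered and of finite range.

In Subsection \ref{res} we will construct an array $\Phi$ with $D\Phi\equiv0$ and $\Phi^*\Phi\equiv I$. Put $\tD:=D+\Phi\Phi^*$ and
\begin{equation}
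\CM(S,B):=\begin{pmatrix}\tD&S\\S^*&B\end{pmatrix}
\quad\text{in } L^2(\R^2)\oplus\ell^2(\Ga;\C^m).
\end{equation}
We call the components of $y\in\ell^2(\Ga;\C^m)$ the {\it auxiliary variables}. A self-adjoint operator is {\it good} if it has a tempered inverse. Negligible changes preserve goodness, and so do the following two operations.

{\it Substitution.} If $w$ and $\tD w$ are arrays, the change $u\mapsto u+wy$ turns $\CM(S,B)$ into
\begin{equation}\label{subst}
\CM\bigl(S+\tD w,\ B+S^*w+w^*S+w^*\tD w\bigr).
\end{equation}

{\it Copying.} Let $\Lambda$ be a tempered linear function of the variables of a quadratic form, with values in $\ell^2(\Ga;\C^p)$. Add variables $y'$, $\mu$ and the term $2\re\lu\mu,y'-\Lambda\ru$, and replace $\Lambda$ by $y'$ in any of the tempered terms of the form. Putting $y'=\Lambda+y''$ and shifting $\mu$, we see that the new form is congruent to the old one plus $2\re\lu\mu,y''\ru$.

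\section{Description of the approach and proof of the main result}\label{approach}

By \eqref{On} and Baire's theorem, part (b) of Theorem \ref{main} follows from the next statement.

\begin{thm}\label{one}
Let $g\in\CU$ and $n>0$. Every $C^\infty$-neighbourhood of $g$ contains a metric from $\CO_n$ which is conformal to $g$.
\end{thm}

\subsection{The main idea}

We first perturb $g$ so that a thin tube of rays near $\ga_0$ becomes closed. The tube carries at least $c/h$ quasimodes per cell at the energy $h^{-2}$. The constant $c$ is very small and we have no control over it. Because these quasimodes are resonant, an arbitrarily weak potential can use them to imitate any periodic perturbation of finite range and of rank $c'/h$ per cell. The constant $c'$ deteriorates as the range grows.

It remains to open a gap by perturbations of such small rank. We do it in two stages. The first perturbation has short range and rank $O(1/(Th))$, with $T$ large. It reflects almost all rays once in time $T$, and leaves only $O(\eta/h)$ eigenvalues in a fixed interval around zero. Here $\eta$ can be made arbitrarily small after $T$ has been chosen. The second perturbation removes these eigenvalues. Its range is long, but it depends only on $T$, while its rank is proportional to $\eta$.

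\subsection{The resonator}\label{res}

Fix $g\in\CU$. Label the rays close to $\ga_0$ by the points $z$ of a section placed just before the arc from Property B. Let $R$ be the return map, so that $R(0)=0$. Let $\chi\ge0$ be a smooth function on $\To$ which is supported near that arc, vanishes near the rest of the curve, and equals one near the segment between the conjugate points. For a metric close to $g$, denote by $If(z)$ the integral of $f$ along the ray $z$ during one passage near the arc.

\begin{lem}\label{lens}
There is a closed disc $\De_0$ centred at $0$ with the following properties.

{\rm(i)} For every metric close to $g$, the map $f\mapsto I(\chi f)$ from $C^\infty(\To)$ to $C^\infty(\De_0)$ has a continuous right inverse.

{\rm(ii)} Let $\Theta$ be an area preserving diffeomorphism, supported in the interior of $\De_0$ and $C^\infty$-close to the identity. Then $R\circ\Theta$ is the return map on $\De_0$ of a metric $e^{2w}g$, where $w\to0$ in $C^\infty$ as $\Theta\to\mathrm{id}$.
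\end{lem}

\begin{proof}
Consider $N=I\chi I^*$ on a small disc of rays. Its kernel $N(z,z')$ is the sum, over the intersection points of the two geodesics, of $\chi/|\sin(\text{angle})|$ times a smooth positive factor. In Fermi coordinates the geodesics are graphs $y=y(s;z)$. For a unit vector $\theta$, the function $(y(s;z+r\theta)-y(s;z))/r$ is smooth in $(s,z,r,\theta)$ and close to a non-trivial Jacobi field. Its zeros are therefore simple, and by Sturm's theorem one of them lies in $\{\chi=1\}$. Hence
\[
N(z,z+r\theta)=|r|^{-1}A(z,r,\theta),
\]
where $A$ is smooth, positive and even in $(r,\theta)$. Thus $N\ge0$ is a classical elliptic pseudodifferential operator of order $-1$.

By G\aa rding's inequality, $\lu Nf,f\ru\ge c\|f\|^2_{-1/2}$ if $f$ is supported in a sufficiently small disc $\De_1$. Indeed, on such functions the ratio $\|f\|_{-1}/\|f\|_{-1/2}$ tends to zero with the radius. Take a disc $\De_0$ in the interior of $\De_1$, and regard both as subsets of a flat torus. Choose real functions $\psi\in C_0^\infty(\De_1)$ and $\psi_1$ with $\psi^2+\psi_1^2>0$, such that $\psi=1$ and $\psi_1=0$ near $\De_0$. The operator
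\[
\widetilde N:=\psi N\psi+\psi_1(1-\De)^{-1/2}\psi_1
\]
is elliptic, non-negative and injective, hence invertible. It stays invertible for nearby metrics. The operator $I^*\psi\widetilde N^{-1}$, composed with an extension operator, is a right inverse on a neighbourhood of $\De_0$. This proves (i).

For the metric $e^{2w}g$ with $w=\chi f$, the return map is $R\circ\Theta_w$ with $\Theta_w$ close to the identity. Let $G_w\in C^\infty(\De_0)$ be the generating function of $\Theta_w$, normalised by the action. By the first variation of length, the derivative of $w\mapsto G_w$ is $\pm I$ (for the metric $e^{2w}g$), followed by a change of variables close to the identity. The functions $G_w$ and $A$, this change of variables and $I^*$ are all obtained by solving ordinary differential equations and applying the implicit function theorem. So they are smooth and tame in $w$ in the sense of \cite{Ha}.

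Commuting $N$ with a constant vector field amounts to differentiating $A$ in $z$. The Leibniz rule and interpolation therefore give
\[
\|f\|_s\le C_s\bigl(\|\widetilde Nf\|_{s+1}+\|w\|_{s+s_0}\|\widetilde Nf\|_1\bigr)
\]
with a fixed $s_0$. Thus our right inverse is a smooth tame family. A smooth tame map whose derivative has a smooth tame family of right inverses has a smooth local right inverse \cite[Part III, Theorem 1.1.3]{Ha}. Applying this to $f\mapsto G_{\chi f}$, we obtain (ii).
\end{proof}

Let $\CG$ be the finite set of all $\ga\in\Ga$ such that $\ga_0$ meets $\ga_0+\ga$. It is symmetric, and by Property C it generates $\Ga$. Fix a bounded neighbourhood $\CT\subset\R^2$ of $\ga_0$ such that $\CT\cap(\CT+\ga)=\emptyset$ for $\ga\notin\CG$.

\begin{lem}\label{spot}
Arbitrarily $C^\infty$-close to $g$ there is a conformal metric $g_1$ with a closed transversal disc $\De$ for which the following holds. Let $Z$ be the union of the rays through $\De$, and $Z':=Z\cup\iota Z$.

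{\rm(i)} The rays in $Z$ are closed and have a common minimal period $\tau$. The set $Z=\De\times\R/\tau\Z$ embeds in $S^*\To$ and is disjoint there from $\iota Z$. The other periodic points of the geodesic flow in $S^*\To$ form a null set.

{\rm(ii)} The set $Z'$ crosses $Z'+\ga$ for all $\ga\in\CG$. There is a compact $\iota$-invariant neighbourhood $\CK$ of $Z'$ which crosses $Z'$ inside $\CT$, is disjoint from $Z'+\ga$ for $\ga\ne0$, and is such that every ray meets the interior of a translate of $\CK$.

{\rm(iii)} Let $\De'$ be a closed disc in the interior of $\De$. One can choose $w_h$, bounded in $C^\infty$, so that the monodromy of the equation $Du=0$ along $Z$ is microlocally the identity near $\De'$.
\end{lem}

\begin{proof}
Step 1. Creating periodic points.

By Lemma \ref{lens} we may perturb $R$ freely near $0$. Make its rotation number irrational and its first Birkhoff coefficient non-zero. Bring $R$ to Birkhoff normal form of high order and cut off the generating function of the remainder in a small disc. This change is small in any given $C^m$ norm. Near $0$, in symplectic polar coordinates, we now have $R(J,\theta)=(J,\theta+K'(J))$ with $K''\ne0$.

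Take a small $J_0>0$ with $K'(J_0)=2\pi p/q$. Then $R$ is the composition of the rotation by $2\pi p/q$ and the time one map of $K_1:=K-2\pi pJ/q$. Up to a constant, $K_1=\pm P^2/2$, where $P=P(J)$ is a local coordinate near $J_0$. The coordinates $P$ and $Q:=\theta/P'(J)$ are canonical near $(J_0,0)$.

Add $\pm\omega^2Q^2/2$, with a cut-off, to $K_1$ near $(J_0,0)$, and do the same near the rotated points so that the result is invariant under the rotation. Take $\omega=2\pi/l$ with a large integer $l$. This is a $C^\infty$-small change, after which $R^{ql}=\mathrm{id}$ near $(J_0,0)$. Choose there a small disc $\De$ whose points have the same minimal period and whose iterates over one period are disjoint. The return time is constant on $\De$, because its differential equals the change of the Liouville form under the return map. The rays are closed in the plane, since they follow $\ga_0$.

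Step 2. Removing the other periodic points.

Before Step 1, fix a neighbourhood $\CT'\subset\To$ of the projection of $\ga_0$. Take it so thin that, for all metrics near $g$, the geodesics contained in $\overline{\CT'}$ follow $\ga_0$ and meet the section (up to reversal) only in the interior of $\De_0$. We may assume that $Z$ projects into $\CT'$.

We make two more small perturbations. The first is a Hamiltonian perturbation of $R$, supported in $\De_0$ away from the iterates of $\De$ and realised by Lemma \ref{lens}. The second is a conformal perturbation supported outside $\overline{\CT'}$. In each case we take the generating function to be $\sum_jt_jf_j$. Here the $f_j$ are very small, their span is dense among the allowed functions, and the $t_j$ are independent and uniformly distributed in $[0,1]$.

Consider a periodic orbit which meets the region being perturbed. A perturbation concentrated near a simple point of this orbit displaces its first return to first order. Hence so does some $f_j$. Near this orbit, its minimal period and the given parameter, the closing condition for a fixed initial point then holds for at most one value of $t_j$. Countably many such neighbourhoods cover all such orbits. By Fubini's theorem, for almost all parameters these orbits fill a null set. The first perturbation deals with the orbits contained in $\overline{\CT'}$. The second deals with all others and does not affect the former. This proves (i).

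Step 3. Crossings.

Distinct branches of geodesics can meet only transversally, and transversal intersections are stable. Suppose that $g_1$ is close enough to $g$ and $Z$ is close enough to $\ga_0$. Then $Z'$ crosses $Z'+\ga$ for $\ga\in\CG$, and it crosses itself inside $\CT$. By Property C and the compactness of $S^*\To$, every ray has a translate containing a point which crosses $Z'$ inside $\CT$. If the ray does not lie in a translate of $Z'$, this point has a neighbourhood disjoint from all such translates. Take for $\CK$ a small closed neighbourhood of $Z'$ together with finitely many such neighbourhoods and their images under $\iota$. This proves (ii).

Step 4. Quantum corrections.

Continuing the microlocal solutions $F(1\otimes v)$ once around $Z$ defines the monodromy operator $v\mapsto Mv$, see \cite{SZ}. It is microlocally unitary. The classical return map on $\De$ is the identity, so $M$ is a constant phase times a pseudodifferential operator.

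Multiplying the metric by $e^{2h^jw}$, $j\ge1$, adds to the equation a potential with leading term $-h^{j-1}w$. By the transport equation, this multiplies $M$ by an operator with symbol $\exp(ih^{j-1}\oint w)+O(h^j)$, where the integral is over one period. By Lemma \ref{lens}(i), we can choose $w=\chi f$ so that $Iw$ is prescribed near $\De'$ and vanishes on the other iterates of $\De$. So $\oint w$ can be any real function near $\De'$.

With $j=1$ we achieve $M=I+O(h)$. If $M=I+O(h^{j-1})$, then by unitarity the leading error has an imaginary symbol, and we remove it in the same way. Borel summation gives (iii).
\end{proof}

From now on $g_1$ is fixed. The disc $\De'$ will be chosen later, always with $|\De'|>\frac34|\De|$. Take $n\ge|\De|/(4\pi h)$ functions $v_a$ as in (F2) for $\De'$. By (iii), the solutions $\tau^{-1/2}F(1\otimes v_a)$ close up to quasimodes $\phi_a^+$, microlocalised in $Z$ and supported in $\CT$. Their Gram matrix is $I+O(h)$, and we orthonormalise them. The functions $\sqrt2\re\phi_a^+$ and $\sqrt2\im\phi^+_a$ are the columns $\phi_j$ of the array $\Phi$. Their number is
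\begin{equation}\label{m0}
m_0\ge\frac{|\De|}{2\pi h}.
\end{equation}
The translates of $Z$ and $\iota Z$ are pairwise disjoint, so $D\Phi\equiv0$ and $\Phi^*\Phi\equiv I$.

\subsection{Removing most of the eigenvalues}\label{towers}

\begin{lem}\label{pseudo}
There are constants $C,c,L_0$, depending only on $g_1$ and $\De$, with the following property. Let $T\ge\tau+10$, $\de:=c/T$ and $\eta>0$. Then one can choose $\De'$ and, for small $h$, an operator $V_1=S_1B_1S_1^*$ such that:

{\rm(i)} the array $S_1$ has at most $C/(Th)$ columns, supported in $\{|x|\le L_0\}$; the operator $B_1$ has range $\{0\}$; and $\|V_1\|\le C$;

{\rm(ii)} for $D_1:=\tD+V_1$ and every $k$, the operator $D_1(k)$ has at most $C\eta/h$ eigenvalues in $[-4\de,4\de]$.
\end{lem}

\begin{proof}
Step 1. Towers.

Let $T'$ be very large. A ray never meets its own reversal, and almost every point of $S^*\To\setminus Z'$ is non-periodic. Take a compact set of non-periodic points of nearly full measure in $S^*\To\setminus Z'$. Cover it by unit flow boxes over finitely many small transversal discs. Choose the discs so small that the boxes $\{|t|\le2T'\}$ over them are embedded and disjoint from their reversals and from $Z'$.

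Go through the discs in turn. From each of them delete the points that come within time $T'$ of a previously retained set or its reversal. The retained sets and their reversals form a section $\Sigma$ with null boundary, whose consecutive hits are at least $T'$ apart. By Poincar\'e recurrence, almost every point of our compact set lies between two consecutive hits. The return time is smooth on an open subset of $\Sigma$ of full measure. Reversal acts freely on the segments between hits.

Exhaust this open subset by small discs and shorten the segments. We obtain finitely many discs $\De_i$ and heights $T_i\in T\Z$, $T_i\ge T'/2$, such that the boxes $\De_i\times[-1,T_i+1]$, their reversals and $Z'$ are pairwise disjoint. We take the discs so small that each time slice of a box has diameter less than one. We add to this family the periodic box $\De'\times\R/\tau\Z$ and its reversal. For suitable $T'$ and $\De'$, the boxes of heights $T_i$ and $\tau$ cover all of $S^*\To$ except a set of measure less than $\eta$, and $\sum_i|\De_i|<\eta$.

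Step 2. Definition of $V_1$.

Fix a real even $\beta\in C_0^\infty(-t_0/10,t_0/10)$ with $\int\beta=1$, and put $\kappa:=\beta*\beta$. For each box take the functions $v_a$ from (F2), and put $e_a(t):=e^{-itD}F(\beta\otimes v_a)$. Then
\begin{equation}\label{gram}
\lu e_a(t),e_b(t')\ru=\kappa(t-t')\de_{ab}+o(1).
\end{equation}
Here and below $o(1)$ refers to operator norms as $h\to0$. The complex conjugates $\overline{e_a(t)}$ belong to the reversed box. Functions from different boxes are orthogonal up to negligible terms. For the periodic box, Lemma \ref{spot}(iii) and the constancy of the period give
\[
e_a(t+\tau)=e_a(t)+o(1),\qquad \phi_a^+=\tau^{-1/2}\int_0^\tau e_a(t)\,dt+o(1),
\]
and $\kappa$ in \eqref{gram} is understood periodically.

Put $t_j:=(j-\frac12)T$. Let $V_1$ be the sum of the operators
\[
u\mapsto\lu u,\overline{e_a(t_j)}\ru\, e_a(t_j)+\lu u,e_a(t_j)\ru\,\overline{e_a(t_j)}
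\]
and of all their lattice translates. The sum is over the non-periodic boxes (one from each reversed pair), all $a$, and all $t_j\in(0,T_i)$. Up to a negligible change, each $e_a(t_j)$ is supported in a ball of fixed radius, and we may use its translate near the origin. Taking $\re e_a(t_j)$ and $\im e_a(t_j)$ as columns, we get (i).

Step 3. An estimate along the boxes.

Fix $k$ and pass to the fibre. The boxes are disjoint in $S^*\To$, so the relations above remain true for the periodised functions. For each pair of boxes form the vectors $p(t):=(\lu u,e_a(t)\ru)_a$ and $q(t):=(\lu u,\overline{e_a(t)}\ru)_a$. Let $\CA u$ be the collection of all these functions of $t$, with the $L^2$ norm. By \eqref{gram}, $\|\CA\|\le C$.

Let $\|u\|=1$ and $\|D_1u\|\le4\de$. On a non-periodic box, with $p_j:=p(t_j)$ and $q_j:=q(t_j)$, we have
\begin{equation}\label{ode}
p'=-i\sum_j\kappa(t-t_j)q_j+f_1,\qquad q'=i\sum_j\kappa(t-t_j)p_j+f_2 .
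\end{equation}
The total $L^2$ norm of $f=(f_1,f_2)$ over all boxes is at most $C\de+o(1)$. Assume in addition that $p(0)=p(T_i)=0$ on each non-periodic box. These are at most $C\eta/h$ linear conditions on $u$.

Put $\sigma^2:=\sum_j(|p_j|^2+|q_j|^2)$. We integrate the derivative of $\im\lu p,q\ru$ over $[0,T_i]$; the boundary terms vanish. Near $t_j$ we have $p=p_j-i\kappa_1(t-t_j)q_j$ and $q=q_j+i\kappa_1(t-t_j)p_j$ up to integrals of $f$, where $\kappa_1$ is the odd primitive of $\kappa$. Since $\int\kappa=1$ and $\int\kappa\kappa_1=0$, we obtain
\[
\sigma^2\le C\|f\|\bigl(\sigma+\|(p,q)\|\bigr).
\]
Directly from \eqref{ode} we also have $\|(p,q)\|\le C\sqrt T\sigma+CT\|f\|$. Hence $\sigma\le C\sqrt T\|f\|$ and $\|(p,q)\|\le CT\|f\|$, with $C$ independent of $T_i$.

On the periodic box, the term $\Phi\Phi^*$ gives $p'=-i\tau^{-1}\int_0^\tau p+f_1$ and $p(\tau)=p(0)+o(1)$, and similarly for $q$. So here $\|(p,q)\|\le C\tau\|f\|+o(1)$. Altogether,
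\[
\|\CA u\|+\|V_1u\|+\|\Phi^*u\|\le CT\de+o(1),
\]
and therefore $\|Du\|\le CT\de+o(1)$. We have $\hat\kappa(\lambda)\ge1-C\lambda^2$. If $c=T\de$ is small, it follows that
\begin{equation}\label{half}
\lu(\hat\kappa(D)-\CA^*\CA)u,u\ru\ge\tfrac12 .
\end{equation}

Step 4. Counting.

Let $\nu$ be the sum over all boxes of the height times the number of functions $v_a$. We can assume that $2\pi h\nu\ge\vol(S^*\To)-2\eta$. By \eqref{weyl} and \eqref{gram}, up to errors $o(h^{-1})$,
\[
\tr\hat\kappa^2(D)=\frac{\vol(S^*\To)}{2\pi h}\|\kappa\|^2,\quad
\tr\hat\kappa(D)\CA^*\CA=\nu\|\kappa\|^2,\quad
\tr(\CA^*\CA)^2\le\nu\|\kappa\|^2 .
\]
So the square of the Hilbert--Schmidt norm of $\hat\kappa(D)-\CA^*\CA$ is at most $C\eta/h$. A subspace on whose unit vectors \eqref{half} holds therefore has dimension at most $C\eta/h$. By Step 3, the spectral subspace of $D_1(k)$ for $[-4\de,4\de]$ contains such a subspace of codimension at most $C\eta/h$. This proves (ii).
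\end{proof}

\subsection{Removing the remaining eigenvalues}\label{patch}

Let $f$ be a smooth function with compactly supported derivative. Then $f(D_1(k))$ is Lipschitz in $k$, with a constant independent of $h$ and $\eta$. Indeed, $V_1$ and $\Phi\Phi^*$ are bounded and have bounded range, and $[x,D]$ is $h$ times a first order operator. The identity $\|h\nabla u\|^2=\|u\|^2+2h\lu Du,u\ru$ then gives
\[
\|[x,D_1](D_1-z)^{-1}\|\le C(1+|z|)^{1/2}/|\im z|,
\]
and the Helffer--Sj\"ostrand formula bounds $[x,f(D_1)]$.

\begin{lem}\label{section}
Suppose that each $D_1(k)$ has at most $r$ eigenvalues in $[-4\de,4\de]$. Then there are a number $n_0\le Cr$, a conjugation invariant subspace $X\subset L^2(\Omega)$ with $\dim X\le Cr$, and a trigonometric polynomial $V_2(k)=\overline{V_2(-k)}$ of degree at most $C$, whose values are self-adjoint operators in $X\oplus\C^{n_0}$ of norm at most $C$, such that
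\[
\bigl\|\bigl(D_1(k)\oplus0+V_2(k)\bigr)^{-1}\bigr\|\le4/\de\quad\text{for all }k .
\]
The constant $C$ depends on $\de$ and on the above Lipschitz constants, but not on $h$ or $r$.
\end{lem}

\begin{proof}
We write $A(k):=D_1(k)\oplus0$. Fix a small absolute constant $\ep$. Divide the torus of quasimomenta into equal small cells by a grid which is invariant under $k\mapsto-k$ and has the four fixed points of this map among its vertices. Applying the Lipschitz bound to smooth step functions, we choose the grid so fine that
\begin{equation}\label{dk}
\|\one_{D_1(k)\le a}\one_{D_1(k')\ge a+\de/2}\|\le\ep,\qquad a\in\tfrac\de2\Z\cap[-4\de,4\de],
\end{equation}
for $k,k'$ in the same closed cell. Then the numbers of negative eigenvalues at $k$ and $k'$ differ by at most $r$. Their total variation is thus at most $n_1:=Cr$. We put $\C^{n_0}:=\C^{n_1}\oplus\C^{n_1+r}$.

For a vertex $v$ let $E_v:=\one_{D_1(v)<0}\oplus a_v\oplus0$. Here $a_v=a_{-v}$ is a real projection in $\C^{n_1}$, chosen so that the rank of $E_v$ does not depend on $v$. We call a projection $E$ of this rank {\it $(k,b)$-standard} if
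\[
\|(E-\one_{A(k)<0})\one_{|A(k)|>b}\|\le C_1\ep .
\]
The absolute constant $C_1$ will increase a bounded number of times. By \eqref{dk}, a $(k,b)$-standard projection is $(k',b+\de)$-standard for all $k'$ in the same cell, if $b\in\{0,\de,2\de\}$. We extend $E_v$ to a Lipschitz family $E(k)=\overline{E(-k)}$ of $(k,3\de)$-standard projections. The involution acts freely on edges and cells, so it suffices to treat one from each pair.

Let $Y=Y(v,b)$ be the sum of $\C^{n_1}$ and the spectral subspace of $D_1(v)$ for $[-b,b]$. Let $E$ be $(v,b)$-standard and vanish on $\C^{n_1+r}$. Then $E$ is $O(\ep)$-close to
\[
E^\flat:=\one_{(1/2,\infty)}(P_YEP_Y)\oplus\one_{D_1(v)<-b},
\]
where $P_Y$ is the orthogonal projection onto $Y$. Applying $\one_{(1/2,\infty)}$ to the segment from $E$ to $E^\flat$, we get a uniformly Lipschitz deformation through standard projections. This reduces the extension problem to one for projections in $Y$.

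For an edge $vv'$ take $Y(v,\de)$. Two projections of equal rank in $Y$ are joined by a path of bounded length. This gives $E(k)$ on the edges.

For a cell with vertex $v$ take $Y(v,2\de)$. We have to contract a Lipschitz loop $E(t)$, $t\in[0,1]$, of projections in $Y$. Parallel transport gives Lipschitz unitaries $U(t)$ with $E(t)=U(t)E(0)U(t)^*$ and $U(0)=I$. The operator $U(1)$ commutes with $E(0)$. Multiplying $U(t)$ on the right by $\exp(-t\log U(1))$, we may assume that $U(1)=I$. Embed a second copy of $Y$ in $\C^{n_1+r}$, and let $O_s$ be the rotation by the angle $s$ in $Y\oplus Y$. As $s$ goes from $0$ to $\pi/2$, the loops
\[
(U\oplus I)\,O_s\,(I\oplus U^{-1})\,O_s^{-1}
\]
deform $U\oplus U^{-1}$ to the identity. Conjugating $E(0)\oplus0$ by them contracts our loop. All Lipschitz constants here are independent of the dimension.

Now take a smooth $\zeta$ with $0\le\zeta\le1$, equal to one on $[-3\de,3\de]$ and supported in $[-4\de,4\de]$. Put
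\[
V(k):=\zeta(A)\bigl(\de(I-2E(k))-A\bigr)\zeta(A),\qquad A=A(k).
\]
Up to an error $O(\ep\de)$, the operator $A+V$ is a direct sum. On the range of $\one_{|A|\le3\de}$ it is $\de$ times a unitary involution. On the complement it is $(1-\zeta^2)A+\de\zeta^2\sign A$. Hence $\|(A+V)^{-1}\|\le2/\de$.

The family $V(k)$ is uniformly Lipschitz. Let $X$ be spanned by the spectral subspaces of $D_1(k)$ for $[-4\de,4\de]$, where $k$ runs over a sufficiently fine symmetric net. Compressing $V$ to $X\oplus\C^{n_0}$, and then taking a Fej\'er mean of sufficiently high order, changes $V$ by less than $\de/4$. The size of the net and the order depend only on the Lipschitz constant. The result is $V_2$.
\end{proof}

Let $S_2$ be the array formed by a real orthonormal basis of $X$. The operator $D_1\oplus0+V_2$ is good, and its form involves $u$ only through $\lu\tD u,u\ru$, $S_1^*u$ and $S_2^*u$. Copying $S_1^*u$ and $S_2^*u$, we arrive at the following statement.

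\begin{cor}\label{virtual}
For given $T$ and $\eta$ and for small $h$, there is a good operator $\CM(S,B)$ with
\[
m\le\frac{C}{Th}+\frac{C_T\eta}{h}
\]
auxiliary variables per cell. The columns of $S$ are supported in $\{|x|\le L_0\}$, and the range of $B$ lies in $\{|\ga|\le C_T\}$. Only $m'\le C_T\eta/h$ of the variables enter the matrices $B_\ga$ with $\ga\ne0$. The constants $C$ and $L_0$ do not depend on $T$ or $\eta$, and $C_T$ does not depend on $\eta$.
\end{cor}

\subsection{Replacing the auxiliary variables by the resonator}

In this subsection $(u,v):=\int uv$ is the bilinear pairing. The next lemma rests on a two-dimensional fact: a pair of transversal rays is locally determined by the point of intersection and the sum of the two covectors.

\begin{lem}\label{couple}
Let $\CK_1,\CK_2$ be $\iota$-invariant compact sets which cross inside a bounded open set $U$. Let $x_j$, $y_j$ be real tempered families, supported in a fixed compact subset of $U$, with $\WF(x)\subset\CK_1$ and $\WF(y)\subset\CK_2$. Then there is a real $W\in C_0^\infty(U)$, tempered in each $C^l$, with the following property. For every real tempered family $\phi$ with $D\phi\equiv0$,
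\begin{equation}\label{holo}
W\phi\equiv\sum_j\bigl[(y_j,\phi)\,x_j+(x_j,\phi)\,y_j\bigr]+Dw,
\end{equation}
where $w$ is real, tempered and supported in $U$. Given $\ep>0$, we can also arrange the following: if $\WF(\phi)$ avoids all rays through $\CK_1\cup\CK_2$, then $w$ is supported within distance $\ep$ of $\supp\phi$.
\end{lem}

\begin{proof}
It is enough to find complex $W$ and $w$ and take real parts. Adding to $x_j$ or $y_j$ a term $Dw'$, with $w'$ tempered and supported in $U$, changes the sum in \eqref{holo} only by a term of the same kind. We use microlocal partitions of unity and (F1) to split the sum into finitely many pieces. In each piece $x$ and $y$ are microlocalised in arbitrarily small neighbourhoods of points $(x_0,\xi)$ and $(x_0,\xi')$, where $x_0\in U$ and $\xi,\xi'$ are non-parallel unit covectors. We treat one piece, inside a disc $U_0\subset U$ of diameter less than $\ep$ around $x_0$.

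For any $u\in H^2(U_0)$, put $\mathcal E(u):=h^{-C}\|Du\|+O(h^\infty)\|u\|$, with norms in $L^2(U_0)$. Microlocally off $S^*\R^2$, the function $u$ is $O(\mathcal E(u))$. Microlocally near $(x_0,-\xi)$ we have $u=P_1a_1(u)+O(\mathcal E(u))$ by (F2). Here $a_1(u)\in L^2(\R)$ is a tempered linear function of $(u,Du)$, and
\[
P_1a(x)=\frac1{2\pi h}\int e^{i\Psi_1(x,\alpha)/h}\,b_1(x,\alpha;h)\,\hat a(\alpha)\,d\alpha .
\]
The amplitude $b_1$ is elliptic and $\Psi_1$ is a complete integral of the eikonal equation. Define $P_2$, $a_2$ and $\Psi_2$ in the same way near $(x_0,-\xi')$.

The map $Q:a\otimes a'\mapsto P_1a\cdot P_2a'$ is an oscillatory integral operator from $L^2(\R^2)$ to $L^2(\R^2)$ with phase $\Psi_1(x,\alpha)+\Psi_2(x,\alpha')$. The columns $\partial_x\partial_\alpha\Psi_1$ and $\partial_x\partial_{\alpha'}\Psi_2$ of its mixed Hessian are non-zero tangent vectors to the unit circle at $-\xi$ and $-\xi'$. They are linearly independent. So $Q$ is an elliptic Fourier integral operator associated with a canonical transformation, and its transpose $Q^t$ is microlocally invertible. We can therefore find a tempered $W\in C_0^\infty(U_0)$, microlocalised near $(x_0,\xi+\xi')$, with
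\[
Q^tW\equiv\sum_jP_1^tx_j\otimes P_2^ty_j .
\]

A covector near $\xi+\xi'$ is a sum of two unit covectors in exactly two ways, which differ by the order of the terms. Hence, up to an error $O(\mathcal E(u))$, only two terms contribute to $\int W\phi u$. They are
\[
\int W\,P_1a_1(u)\,P_2a_2(\phi)\qquad\text{and}\qquad\int W\,P_1a_1(\phi)\,P_2a_2(u).
\]
By the choice of $W$, and with the same error, they equal $\sum_j(x_j,u)(y_j,\phi)$ and $\sum_j(x_j,\phi)(y_j,u)$. Thus the pairing of
\[
W\phi-\sum_j\bigl[(y_j,\phi)\,x_j+(x_j,\phi)\,y_j\bigr]
\]
with every $u$ is $O(\mathcal E(u))$. By the Hahn--Banach theorem this function equals $Dw$ plus a negligible term, with $w$ tempered and supported in $\overline{U_0}$.

Summing over the pieces gives \eqref{holo}. In the situation of the last assertion, the coefficients $(x_j,\phi)$ and $(y_j,\phi)$ are negligible for each piece separately. Then only the discs $U_0$ which meet $\supp\phi$ contribute to $w$.
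\end{proof}

\begin{lem}\label{real}
Let $\CM(S,B)$ be good and have $m$ auxiliary variables per cell. Suppose that the columns of $S$ are supported in $\{|x|\le L_0\}$, that the range of $B$ lies in $\{|\ga|\le L\}$, and that only $m'$ variables enter the $B_\ga$ with $\ga\ne0$. There are constants $C_0$, depending on $g_1$, $\De$, $L_0$, and $C(L)$, depending also on $L$, such that the following holds. If
\begin{equation}\label{budget}
C_0m+C(L)m'\le m_0,
\end{equation}
then for every $l$ and all small $h$ there is a real $W\in C^\infty(\To)$ with $\|W\|_{C^l}\le1$ for which $D+W$ is invertible.
\end{lem}

\begin{proof}
Step 1. Moving the columns to the resonator.

We use Lemma \ref{spot}(ii), a microlocal partition of unity and (F1), and take real parts. This gives
\[
S\equiv\sum_{\ga}S_\ga\tau_\ga+Dw .
\]
Here the columns of the arrays $S_\ga$ are supported in $\CT$, and $\WF(S_\ga)\subset\CK$. The finite set of indices $\ga$ and the support of $w$ depend only on $g_1$, $\De$ and $L_0$. We may write $\tD w$ instead of $Dw$, because the difference $\Phi\Phi^*w$ can be included in the sum. Remove $\tD w$ by the substitution \eqref{subst}, and copy each $\tau_\ga y$. Now all columns of the new array $S$ are supported in $\CT$, and $\WF(S)\subset\CK$.

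Next, the substitution with $w=-\Phi\Phi^*S$ replaces $S$ by $(I-\Phi\Phi^*)S$, up to a negligible term. The set $\CK$ avoids $Z'+\ga$ for $\ga\ne0$, so this only adds combinations of the $\phi_j$ to the columns. We obtain a good operator with at most $Cm$ auxiliary variables and
\begin{equation}\label{adm}
\WF(S)\subset\CK,\qquad \Phi^*S\equiv0 ,
\end{equation}
whose columns are supported in $\CT$. The terms added to $B$ in this step have range bounded independently of $L$.

Step 2. Shortening the range.

The set $\CG$ generates $\Ga$ and contains $0$. Consider a term $\lu B_\ga\tau_\ga y,y\ru$ and write $\ga$ as a sum of elements of $\CG$. Copying along the corresponding path, we replace this term by terms with range in $\CG$. The new variables have zero columns.

For the terms created in Step 1 this needs at most $Cm$ new variables in total. For the original terms it needs at most $C(L)m'$. By \eqref{budget} we end up with at most $m_0$ variables. We add further ones, with zero columns and with $B=I$ on them, to make the number exactly $m_0$. Now $\CM(S,B)$ is good, \eqref{adm} holds, and the range of $B$ lies in $\CG$.

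Step 3. Two potentials.

Apply Lemma \ref{couple} with $U=\CT$, with the columns of $S$ as the $x_j$, and with $y_j=\phi_j$. Let $W_1$ be the sum of all lattice translates of the resulting function. By \eqref{holo} and \eqref{adm},
\[
W_1\Phi\equiv S\Phi^*\Phi+\Phi S^*\Phi+Dw\equiv S+Dw ,
\]
and in particular $\Phi^*W_1\Phi\equiv0$. The columns of $w$ are supported in $\CT$. For the contribution of the untranslated function this holds because $U=\CT$. For the other translates it follows from the last assertion of Lemma \ref{couple}.

Make the substitution \eqref{subst} with $(I-\Phi\Phi^*)w$ in place of $w$. Since $D\Phi\equiv0$ and $\Phi^*S\equiv0$, it shows that $\CM(W_1\Phi,B')$ is good, where
\[
B':=B+S^*w+w^*S+w^*Dw .
\]
By the choice of $\CT$, the range of $B'$ still lies in $\CG$.

For each $\ga\in\CG$ the sets $Z'$ and $Z'+\ga$ cross. We apply Lemma \ref{couple}, with $U$ a large disc, to the families $x_j=\phi_j$ and $y_j=\frac12\sum_i(B'_\ga)_{ij}\tau_\ga\phi_i$. Summing over $\ga\in\CG$ and over all translates, we get a real periodic $W_2$, tempered in each $C^l$, with $\Phi^*W_2\Phi\equiv B'$.

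Step 4. Weak coupling.

Put $W:=\ep W_1+\ep^2W_2$ with $\ep=h^N$. Suppose that $(D+W)u=f$. Write $u=v+\ep^{-1}\Phi y$ with $y:=\ep\Phi^*u$, so that $\Phi^*v$ is negligible relative to $\|u\|$. We use the equation itself and its image under $\ep^{-1}\Phi^*$. Since $D\Phi\equiv0$ and $\Phi^*W_1\Phi\equiv0$, they give
\[
\CM(W_1\Phi,B')\begin{pmatrix}v\\y\end{pmatrix}
=\begin{pmatrix}f\\ \ep^{-1}\Phi^*f\end{pmatrix}+O(\ep h^{-C})\bigl(\|v\|+\|y\|\bigr),
\]
with $C$ independent of $N$. The operator on the left is good, so for large $N$ the error term can be absorbed. We get $\|u\|\le h^{-C'}\|f\|$, and the self-adjoint operator $D+W$ is invertible. For large $N$ we also have $\|W\|_{C^l}\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{one}}

Choose $g_1$ and $\De$ by Lemma \ref{spot}, with $g_1$ in the given neighbourhood of $g$. This fixes $C$ and $L_0$ in Corollary \ref{virtual}, and $C_0$ in Lemma \ref{real}. Choose $T$ so large that $C_0C/T<|\De|/(4\pi)$. This fixes $L=C_T$. Then choose $\eta$ so small that
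\[
(C_0+C(L))\,C_T\,\eta<|\De|/(4\pi).
\]
This fixes the boxes, $\De'$ and $w_h$.

By \eqref{m0}, the operator from Corollary \ref{virtual} satisfies \eqref{budget} for all small $h$. Lemma \ref{real} and \eqref{conf} show that $h^{-2}$ is not in the spectrum for the metric
\[
(1-2hW)\,e^{2hw_h}g_1 .
\]
This metric is conformal to $g$. It tends to $g_1$ in $C^l$ as $h\to0$, and $l$ is arbitrary. Taking $h^{-2}>n$ completes the proof. \qed

\section{Examples}\label{examples}

We prove part (a) of Theorem \ref{main}. An elliptic closed geodesic is non-degenerate, so it persists under $C^2$-small perturbations of the metric. Properties A and B persist with it. So does Property C, by the stability of transversal intersections and the compactness of $S^*\To$. Thus $\CU$ is open. Now let $g_0$ be any smooth periodic metric and let $\ep>0$.

Step 1. A closed curve of small curvature.

Curves of geodesic curvature at most $\ep$ are trajectories of the control system $X+uV$, $|u|\le\ep$, on $S^*\To$. Here $X$ is the geodesic vector field and $V$ generates the rotation of the fibres. The field $X$ preserves volume, and $X$, $V$, $[X,V]$ span the tangent space. Hence any two points of $S^*\To$ are joined by such a trajectory \cite[Chapter 8]{AS}.

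Fix $z\in S^*\To$. Take a trajectory $\alpha$ from $z$ to $\iota z$ which passes through all points of a very fine net, and a trajectory $\alpha'$ from $\iota z$ to $z$. The reversed trajectories $\bar\alpha$ and $\bar\alpha'$ also go from $z$ to $\iota z$ and from $\iota z$ to $z$, with opposite displacements in the plane. So $\alpha\alpha'\bar\alpha\bar\alpha'$ lifts to a closed curve in $\R^2$.

Traverse this curve twice, smooth it and perturb it slightly. We obtain a closed curve $\ga_0$ of curvature less than $2\ep$ which intersects itself transversally in the plane, and whose projection to $\To$ has only finitely many multiple points, all of them transversal double points. After one more small modification, its curvature vanishes near these double points.

If the net is fine enough, the translates of $\ga_0$ pass near every point in nearly every direction. Their union is then connected. The components of its complement are so small that none of them contains a complete curve of curvature at most one.

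Step 2. Making the curve a geodesic.

Let $(s,y)$ be Fermi coordinates along the projection of $\ga_0$, let $\varkappa(s)$ be its curvature, and let $\zeta$ be a cut-off function equal to one near $0$. Put $\varphi:=y\,\varkappa(s)\,\zeta(y/\de)$. For small $\de$ this is a well defined smooth function on $\To$, because $\varkappa$ vanishes near the double points. We have $\|\varphi\|_{C^1}\le C\ep$, and $\ga_0$ is a geodesic of $e^{2\varphi}g_0$.

Next add to $\varphi$ a function $y^2\mu(s)\zeta(y/\de')$, where $\mu$ is supported on two short arcs without double points. The curve remains a geodesic, and the Gaussian curvature along it changes by $-2\mu$. The $C^1$ norm of the new term tends to zero with $\de'$.

On the first arc we make the curvature large, which gives Property B. On the second arc we take for $\mu$ three narrow bumps. They approximate three arbitrary jumps $y'\mapsto y'+c_iy$ in the Jacobi equation. Such jumps, at three nearby points, realise a dense set of transfer matrices in $SL_2(\R)$. So we can make the linearised Poincar\'e map elliptic, which gives Property A.

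All geodesics of the resulting metric have $g_0$-curvature $O(\ep)$. By Step 1, each of them meets a translate of $\ga_0$. The intersection is transversal unless the geodesic is that translate, in which case it crosses itself. This gives Property C. The metric is conformal to $g_0$ and $O(\ep)$-close to it in $C^1$, which proves Theorem \ref{main}(a). \qed

Finally, for metrics of class $C^1$ the operator $H_g$ is defined by its quadratic form, and the sets \eqref{On} are still open. Smooth metrics are dense in $C^1$, so by Theorem \ref{main} each $\CO_n$ is dense. Baire's theorem gives Corollary \ref{C1}. The same argument applies to densities, because all our perturbations are conformal.

\end{document}
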